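# Automorphisms of the affine Cremona group: rigidity beyond the tame subgroup, and a free factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kraft and Stampfli proved that every abstract automorphism of $\operatorname{Aut}(\mathbb A^n_{\mathbb C})$ is inner up to a field automorphism on the tame subgroup. For every $n\ge3$ we extend their theorem to a strictly larger subgroup, and we prove that it fails on the whole group. The failure comes from a structure theorem: over any field, $\operatorname{Aut}(\mathbb A^n)$ is the free product of a subgroup containing all tame automorphisms and a free group of infinite rank. In particular, wild automorphisms exist in every dimension $n\geq 3$ and every characteristic.

## 1. Introduction

Let $k$ be a field, $R=k[x_1,\dots,x_n]$, and $G_n=\operatorname{Aut}_kR\cong\operatorname{Aut}(\mathbb A^n_k)$. Products are compositions of ring automorphisms. The *tame* subgroup $T_n$ is generated by the affine and triangular automorphisms. Equivalently, it is generated by the automorphisms fixing $n-1$ of the variables. Elements outside $T_n$ are *wild*.

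For $k=\mathbb C$, call a group automorphism of $G_n$ *standard* if it is the composite of an inner automorphism and one induced by an automorphism of $\mathbb C$.

### Previous results

- Déserti [Dé] proved that every automorphism of $G_2$ is standard.
- Kraft and Stampfli [KS] proved that, for all $n$, every automorphism of $G_n$ agrees with a standard one on $T_n$.
- For $n=3$, Stampfli [St] extended this to the automorphisms $\exp(fD)$, where $D=-2y\partial_x+z\partial_y$ and $f\in\ker D$. These include Nagata's automorphism. He asked whether every automorphism of $G_n$ is standard.
- The answer is yes for ind-group automorphisms (Kanel-Belov, Yu and Elishev [KYE]) and for automorphisms that are homeomorphisms (Urech and Zimmermann [UZ]).

Wild automorphisms were known for $n=3$, by Shestakov and Umirbaev [SU] in characteristic $0$ and by Kuroda [Ku] in characteristic at least $7$. Their existence for $n\ge4$ is recorded as open in [Ku].

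### New results

Let $k=\mathbb C$. Split the variables into two lists $t$ and $y=(y_1,\dots,y_r)$ with $r\ge1$. Put $B=\mathbb C[t]$ and $Q=\mathbb C(t)$. Consider two kinds of elements of $G_n$.

**(I)** Those commuting with all the scalings $(t,y)\mapsto(t,cy)$, $c\in\mathbb C^*$.

**(II)** Those whose extension to $Q[y]$ fixes $Q,w_2,\dots,w_r$ and sends $w_1$ to $w_1+h$, with $h\in Q[w_2,\dots,w_r]$. Here $w_1,\dots,w_r$ are any generators of the $Q$-algebra $Q[y]$ that are homogeneous for some positive integer weights on the $y_i$.

Let $N_n$ be the group generated by $T_n$ and all these elements, for all splittings. It contains $G_{n-1}$ and $\operatorname{GL}_r(B)$. It also contains $\exp(fD)$ for every nilpotent linear derivation $D$ and every $f\in\ker D$ (Remark 2.1), and so it contains Stampfli's examples.

**Theorem A.** *Let $k=\mathbb C$ and $n\ge3$.*

1. *Every group automorphism of $G_n$ agrees with a standard automorphism on $N_n$.*
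2. *The group $N_n$ is strictly larger than $T_n$. Explicitly, name the variables $t_1,\dots,t_{n-2},x,y$, and put $\tau=t_1\cdots t_{n-2}$ and $w=\tau^2x+y^2$. Then*
$$\phi:\quad t_i\mapsto t_i,\qquad x\mapsto x-2yw-\tau^2w^2,\qquad y\mapsto y+\tau^2w$$
*is a wild element of $N_n$.*

**Theorem B.** *Let $k$ be any field and $n\ge3$. Then*
$$G_n=H*F,$$
*where $H\supseteq T_n$ and $F$ is a free group of rank $\max(|k|,\aleph_0)$ whose elements have Jacobian determinant $1$.*

**Corollary C.** *Let $n\ge3$.*

1. *For $k=\mathbb C$, the group $G_n$ has non-standard automorphisms. More precisely, $\operatorname{Aut}(F)$ embeds in $\operatorname{Aut}(G_n)$ as a subgroup that fixes $T_n$ pointwise and contains no standard automorphism except the identity.*
2. *For $k=\mathbb C$, the group $G_n$ is not generated by its algebraic subgroups.*
3. *For any $k$, the normal closure of $T_n$ is a proper subgroup of $G_n$, and $G_n$ is not Hopfian. Every group of cardinality at most $\max(|k|,\aleph_0)$ is a quotient both of $G_n$ and of its subgroup of Jacobian determinant $1$.*

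Part (1) answers Stampfli's question in every dimension where it was open. Part (2) shows that $G_n$ is not generated by locally finite automorphisms, a question of Furter and Maubach [FM]. In particular it disproves the exponential generators conjecture [vdE, §2.1].

### Method and credits

Sections 2 and 3 prove Theorem A. Section 2 starts from [KS] and, like [KS] and [St], uses torus actions. Section 3 uses Makar-Limanov's method of passing locally nilpotent derivations to an associated graded ring [ML].

Sections 4–7 prove Theorem B and are independent of Sections 2 and 3. We construct a $G_n$-invariant family of degree functions, called walls, each of which divides $G_n$ into two parts. An inequality proved with the Cartier operator shows that distinct walls do not cross. The walls are then the edges of a tree.

Valuations at infinity were used to study polynomial maps and tame groups in [FJ] and [LP]. Computing a Frobenius trace from a leading monomial is an idea found in Knutson [Kn]. Building a tree from non-crossing partitions goes back to Dunwoody [Du]. Birational Cremona groups are known to have free product structures, large quotients and non-standard automorphisms [BLZ, BSY, Zi]. Those results rest on the Sarkisov program and are not used here.

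## 2. Proof of Theorem A(1)

By [KS], it suffices to show that an automorphism $\theta$ of $G_n$ fixing $T_n$ pointwise also fixes the elements of types (I) and (II).

Take weights and generators $w_1,\dots,w_r$ as in (II), with $Q$ in degree $0$. The $Q$-derivation $\partial_i=\partial/\partial w_i$ is homogeneous of degree $-\deg w_i<0$. Choose $c\in B\setminus\{0\}$ with $c\partial_i(R)\subset R$ for all $i$.

A homogeneous $B$-derivation of $R$ of negative degree is triangular, so its exponential is tame. Hence $\theta$ fixes pointwise the group $V$ generated by the automorphisms $\exp(\beta c\partial_i)$, $\beta\in B$. It also fixes the diagonal automorphism $\chi$ that multiplies homogeneous elements of degree $j$ by $2^j$.

**Claim.** *If $\rho\in G_n$ centralizes $V$, then $\rho$ fixes $B$ pointwise and $\rho(w_i)=w_i+\rho_i$ with $\rho_i\in Q$.*

Indeed, $\rho$ preserves the invariant ring $R^V=B$ and commutes with the logarithms $\beta c\partial_i$. Commuting with both $c\partial_1$ and $\beta c\partial_1$ gives $\rho(\beta)=\beta$. So $\rho$ extends $Q$-linearly and commutes with every $\partial_i$. Thus $\partial_j(\rho(w_i)-w_i)=0$ for all $i,j$, which proves the claim.

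**Type (I).** Take $w=y$, all weights equal to $1$, and $c=1$. An element $g$ of type (I) preserves $B$ and $\bigoplus By_i$, so it normalizes $V$. Therefore $\rho=\theta(g)g^{-1}$ centralizes $V$ and is a translation as in the Claim. It also commutes with $\chi$, so $\rho=1$.

**Type (II).** Let
$$\mathcal M=\{h\in Q[w_2,\dots,w_r]: h\partial_1(R)\subset R\},\qquad \phi_h=\exp(h\partial_1).$$
The vector space $\mathcal M$ is graded. Taking logarithms shows that $\phi_h$ preserves $R$ exactly when $h\in\mathcal M$. We prove $\theta(\phi_h)=\phi_h$ for $h\in\mathcal M$ by induction on $\deg h$.

We may assume that $h$ is homogeneous. Put $e=\deg h-\deg w_1$. If $e<0$, then $\phi_h$ is tame, so assume $e\ge0$. For $\nu\in V$ we have
$$\phi_h^{-1}\nu\phi_h=\phi_{\nu(h)-h}\,\nu ,$$
and $\nu(h)-h\in\mathcal M$ has smaller degree than $h$. By induction, $\theta$ fixes the right side. Hence $\psi:=\theta(\phi_h)$ equals $\rho\phi_h$, with $\rho$ as in the Claim.

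The relation $\chi\phi_h\chi^{-1}=\phi_h^{2^e}$ gives $\chi\psi\chi^{-1}=\psi^{2^e}$. Evaluating on $w_i$ for $i\ge2$ yields $2^{-\deg w_i}\rho_i=2^e\rho_i$, so $\rho_i=0$. Thus $\psi=\phi_{h+\rho_1}$, and evaluating on $w_1$ gives $\rho_1=0$ in the same way. ∎

**Remark 2.1.** Let $D\neq0$ be a nilpotent linear derivation, and choose the variables to form a Jordan basis. Let $t$ consist of the variables killed by $D$. Give each other variable as weight its height in its Jordan chain, so that $D$ has degree $-1$. Say $Dy_1=t_1$. Put $w_1=y_1$ and
$$w_i=\sum_{j\ge0}\frac{(-y_1/t_1)^j}{j!}D^jy_i\qquad(i\ge2).$$
These are homogeneous generators of $Q[y]$, and $D=t_1\partial_1$. So $\exp(fD)$ is of type (II) for every $f\in\ker D$.

## 3. Proof of Theorem A(2)

Let $B=\mathbb C[t_1,\dots,t_{n-2}]$. The automorphism $\phi=\exp\big(w(\tau^2\partial_y-2y\partial_x)\big)$ fixes $w$. It is of type (II), with $w_1=y$, $w_2=w$, and weights $1,2$ on $y,x$. We show that it is wild.

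We use a standard fact [Fr, Ch. 1]. For a locally nilpotent derivation $\delta$ of a domain of characteristic $0$, the function $\deg_\delta f=\max\{j:\delta^jf\ne0\}$ is additive on products. In particular, $\delta$ kills every factor of a nonzero element of its kernel.

On $R\subset\mathbb C(t)[y,w]$, consider the weighted degree with $\deg y=1$, $\deg w=\sqrt2$, and $\mathbb C(t)^*$ in degree $0$. Then $x=(w-y^2)/\tau^2$ has degree $2$. The ring $R$ is spanned over $B$ by the elements $x^iy^\epsilon w^j$ with $\epsilon\in\{0,1\}$, and their degrees $2i+\epsilon+j\sqrt2$ are distinct. Denote leading forms by bars. The associated graded domain is then
$$\bar R=B[\bar x,\bar y,\bar w],\qquad \bar y^2=-\tau^2\bar x,$$
and its homogeneous elements are the $\beta\bar x^i\bar y^\epsilon\bar w^j$ with $\beta\in B$.

**Lemma 3.1.** *A homogeneous locally nilpotent derivation $\delta$ of $\bar R$ that kills $\bar w$ and one of $\bar x,\bar y$ is zero.*

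*Proof.* If $\delta\bar y=0$, the relation gives $\delta\bar x=0$. So $\delta\bar x=0$ in both cases, and $\deg_\delta\bar y=\deg_\delta\tau=:m$.

Suppose $m>0$. Then $\delta\bar y$ and $\delta\tau$ are nonzero homogeneous elements whose degrees differ by $1$. One of them is therefore divisible by $\bar y$. This is impossible, because both have $\deg_\delta$ equal to $m-1$. So $m=0$, and $\delta$ kills $\bar y$ and every $t_i$. ∎

Every nonzero locally nilpotent derivation $\partial$ of $R$ induces a nonzero homogeneous locally nilpotent derivation of $\bar R$ that kills $\bar f$ for all $f\in\ker\partial$. Indeed, each $f$ is a linear combination of monomials in $t_i,x,y,w$ of degree at most $\deg f$. So $\deg\partial f-\deg f$ attains its maximum at one of these generators, and we take the graded map of that degree.

Let $(f_1,\dots,f_n)$ be a coordinate system of $R$. Since $n\ge3$, any two coordinates are killed by the partial derivative with respect to a third. By Lemma 3.1, no product $\bar f_i\bar f_j$, including $i=j$, is divisible both by $\bar w$ and by one of $\bar x,\bar y$. Also, at least two coordinates lie outside $B$, which has transcendence degree $n-2$. So exactly one of the following holds:

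- **(a)** $\bar f_i\in B[\bar x,\bar y]\setminus B$ for every $f_i\notin B$;
- **(b)** $\bar f_i\in B[\bar w]\setminus B$ for every $f_i\notin B$.

Two coordinate systems that share $n-1$ coordinates share one outside $B$, so they fall under the same case. The original system satisfies (a), and hence so does its image under any tame automorphism. But $\overline{\phi(y)}=\tau^2\bar w$, so its image under $\phi$ satisfies (b). ∎

## 4. Charts and degrees

From now on $k$ is any field, $n\geq3$, and $G=G_n$. The notation of Sections 2 and 3 is no longer in force.

Put $s=n-2$, and fix an integer $d\ge s+3$ that is nonzero in $k$. Rename the variables $x_1,\dots,x_n$ as $t_2,\dots,t_s,x,y,z$. Define $t_1\in R$ by the equation
$$xy=P(z),\qquad P(\zeta)=\zeta^d+\zeta^{d-2}+\zeta^{d-3}+\sum_{i=1}^st_i\zeta^{i-1}.$$
Put
$$A=k[t_1,\dots,t_s],\qquad K=\operatorname{Frac}A,\qquad S=R\otimes_AK,\qquad \tau=t_1\cdots t_s .$$
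Then $R=A[x,y,z]/(xy-P(z))\subset A[x^{\pm1},z]$. It is a free $A$-module on the monomials $x^iz^l$ and $y^jz^l$, where $i,l\ge0$ and $j\ge1$. Its fraction field is $L=K(x,z)$. We use the volume form
$$\omega=dt_1\wedge\dots\wedge dt_s\wedge\frac{dx}x\wedge dz=-\,dt_1\wedge\dots\wedge dt_s\wedge\frac{dy}y\wedge dz=\pm\, dx_1\wedge\dots\wedge dx_n.$$

For $\lambda,\mu\in K$, define $K$-automorphisms of $S$ by
$$
\begin{aligned}
e_x(\lambda)&:(x,y,z)\mapsto\big(x,\ P(z+\lambda x)/x,\ z+\lambda x\big),\\
e_y(\mu)&:(x,y,z)\mapsto\big(P(z+\mu y)/y,\ y,\ z+\mu y\big).
\end{aligned}
$$
Their inverses are $e_x(-\lambda)$ and $e_y(-\mu)$, and they preserve $\omega$. Let $\Gamma$ be the group they generate. A *chart* is a triple $(X,Y,Z)=(\gamma x,\gamma y,\gamma z)$ with $\gamma\in\Gamma$. It satisfies $XY=P(Z)$ and
$$S=\bigoplus_{i\ge0}K[Z]X^i\ \oplus\ \bigoplus_{j\ge1}K[Z]Y^j.\tag{4.1}$$

### Monomial degrees

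Let $\xi=(\xi_1,\dots,\xi_n)$ generate the field $L$ over $k$, and give the $\xi_i$ real weights. The weighted degree on $k[\xi]$ extends to a function $u:L\to\mathbb R\cup\{-\infty\}$ with
$$u(ff')=u(f)+u(f'),\qquad u(f+f')\le\max(u(f),u(f')).$$
We call $u$ a *monomial degree* in $\xi$. Write $\operatorname{dlog}\xi=\bigwedge_i d\xi_i/\xi_i$, and put $u(h\operatorname{dlog}\xi)=u(h)$. Values on forms always refer to a chosen $\xi$.

Call $u$ *admissible* if $u\ge0$ on $R\setminus\{0\}$ and $u(\omega)=1$ for some such $\xi$. In that case
$$R_u=\{f\in R:u(f)\le0\}$$
is a subring. Elements of $G$ multiply $\omega$ by constants, so $G$ acts on the admissible degrees by $gu=u\circ g^{-1}$.

We use two families of admissible degrees.

- Take any coordinate system of $R$, with nonnegative weights of sum $1$.
- Take the chart $(X,Y,Z)$ of some $\gamma\in\Gamma$, and $0\le\alpha\le d$. Let $u_{\gamma,\alpha}$ be the monomial degree in $(t_1,\dots,t_s,X,Z)$ with weights $(0,\dots,0,\alpha,1)$. It gives $Y$ the degree $d-\alpha$, and it is nonnegative on $S\setminus\{0\}$ by (4.1). It gives $\omega=\tau Z\operatorname{dlog}(t,X,Z)$ the degree $1$.

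For $\alpha=\sqrt2$, the elements $X^iZ^l$ and $Y^jZ^l$ of the $K$-basis of $S$ have pairwise distinct degrees. Every nonzero $f\in S$ thus has a *leading term* in the chart. The degree of $f$ is an integer $m$ exactly when this term is $IZ^m$ with $I\in K^*$. Since $d-\sqrt2>2$, the only basis elements of degree at most $1$ are $1$ and $Z$.

## 5. An inequality from the Cartier operator

**Proposition 5.1.** *Let $f\in S$ have leading term $IZ^m$ in a chart $(X,Y,Z)$, with $m\ge1$. Let $u$ be a monomial degree in $\xi$ with $u(\omega)=1$.*

1. *We have $u(f)\ge m+u(I)-m\,u(\tau)$.*
2. *If every $t_i$ is a rational function of the $\xi_j$ of weight $0$, then $u(Z)\le\max\big(0,\ 2u(f)/m-1\big)$.*

*Proof.* In case (2), $u$ vanishes on $K^*$. So in both cases we may divide $f$ by $I$ and assume $I=1$. The group $\Gamma$ fixes $K$ and $\omega$ and preserves $S$, so we may also assume that the chart is $(x,y,z)$. Write $v=u_{1,\sqrt2}$.

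*Reduction to a finite field.* Choose the following expressions:

- each $\xi_i$ as a quotient of polynomials in $t,x,z$;
- each of $t_i$, $x$, $z$, $f$ and $\omega/\operatorname{dlog}\xi$ as a quotient of polynomials in $\xi$, using only variables of weight $0$ for the $t_i$ in case (2);
- each coefficient of $f$ in the basis of $S$ as a quotient of polynomials in $t$.

The two changes of variables are mutually inverse, and these expressions are compatible. These facts amount to finitely many polynomial identities and the nonvanishing of finitely many polynomials. Let $\Lambda\subset k$ be the subring generated by the nonzero coefficients of all the polynomials involved and by their inverses. Reduce modulo a maximal ideal of $\Lambda$.

The residue field is finite, the identities persist, and none of these polynomials loses a monomial. With the same weights on $\xi$, the hypotheses and the numbers $u(f),u(z),u(\tau)$ are unchanged. So we may assume that $k$ is finite, of characteristic $p$.

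*The Cartier operator.* For $q=p^r$, let $C_q$ be the $r$-th iterate of the Cartier operator on $\Omega^n_{L/k}$; see [BK, §1.3]. It is additive, independent of coordinates, and satisfies $C_q(h^q\eta)=hC_q(\eta)$. For every system $\xi'$ of $n$ generators of $L$ and every $e\in\mathbb Z^n$,
$$C_q(\xi'^{\,e}\operatorname{dlog}\xi')=\begin{cases}\xi'^{\,e/q}\operatorname{dlog}\xi'&\text{if }e\in q\mathbb Z^n,\\0&\text{otherwise.}\end{cases}$$
Any $n$-form can be written $\eta=\Phi\Psi^{-q}\operatorname{dlog}\xi'$ with $\Phi,\Psi\in k[\xi']$. Hence every monomial degree $u'$ in $\xi'$ satisfies
$$u'(C_q\eta)\le u'(\eta)/q.\tag{5.1}$$
Taking $\xi'=(x_1,\dots,x_n)$ shows that $C_q(R\omega)\subset R\omega$. It follows that $C_q(S\omega)\subset S\omega$.

*The computation.* Let $j\in\{0,1\}$, and write $(j+1)q-1=mN+i$ with $0\le i<m$. Define $h\in S$ by
$$C_q\big(\tau^{q-1}f^Nz^i\,\omega\big)=h\,\omega .$$
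The form in parentheses equals
$$\tau^q\big(z^{(j+1)q}+f'\big)\operatorname{dlog}(t,x,z),\qquad\text{with } v(f')<(j+1)q .$$
Applying (5.1) to $v$ and the term containing $f'$ gives $v(h-z^j)<j$. Since $h\in S$, we get $h=1$ if $j=0$, and $h\in z+K$ if $j=1$.

Now apply (5.1) to $u$:
$$u(h)+1\le\frac{(q-1)u(\tau)+Nu(f)+i\,u(z)+1}{q}.$$
As $q\to\infty$, the right side tends to $u(\tau)+(j+1)u(f)/m$. For $j=0$ this proves (1). For (2), take $j=1$ and use $u(\tau)=0$ and $u(z)\le\max(0,u(h))$. ∎

## 6. Walls

### The free generators

For indeterminates $\lambda,\mu$, the commutator
$$\kappa(\lambda,\mu)=e_x(\lambda)\,e_y(\mu)\,e_x(-\lambda)\,e_y(-\mu)$$
is an automorphism of $R[\lambda,\mu]$. It becomes the identity when $\lambda=0$ or $\mu=0$. So we can fix $M\ge1$ such that
$$\kappa(\lambda,\mu)^{\pm1}(f)-f\in\sum_{1\le i,j\le M}R\,\lambda^i\mu^j\qquad\text{for }f\in\{x,y,z\}.$$

Put $a=\tau-1$. Let $\mathcal B$ be the set of monic polynomials $b\in k[\tau]$ that are divisible by $\tau^3$ and not by $a$. It has cardinality $\max(|k|,\aleph_0)$, and $aA+bA=A$ for all $b\in\mathcal B$. Define
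$$\lambda_b=a^M/b,\qquad\mu_b=b^M/a,\qquad g_b=\kappa(\lambda_b,\mu_b).$$
For $1\le i,j\le M$ we have $\lambda_b^i\mu_b^j=a^{Mi-j}b^{Mj-i}\in A$. So $g_b$ and $g_b^{-1}$ preserve $R$, that is, $g_b\in G$. It fixes $A$ pointwise and has Jacobian determinant $1$. The $g_b$ will form a basis of $F$.

### Definition of the walls

Let $(x,Y_b,Z_b)$ be the chart of $e_x(\lambda_b)$, so that $Z_b=z+\lambda_bx$. Put
$$W_b=bZ_b=bz+a^Mx\in R,\qquad v_b=u_{e_x(\lambda_b),\sqrt2}.$$
A **wall** is a degree function of the form $v=gv_b$, with $g\in G$ and $b\in\mathcal B$. Walls are admissible, and $R_{gv_b}=g(A)$. Moreover,
$$A\subset R_{gv_b}\ \Longrightarrow\ g(A)=A.\tag{6.1}$$
Indeed, $g(A)$ is then algebraic over $K$. Since $K$ is algebraically closed in $L$, we get $g(A)\subset K\cap R=A$.

**Lemma 6.1.** *If $f\in R$ has leading term $IZ_b^m$ in the chart $(x,Y_b,Z_b)$, then $I^2\in b^mA$.*

*Proof.* Since $e_x(\lambda_b)$ is an automorphism of $R[1/b]$, we have $I\in A[1/b]$.

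Let $j\geq0$ be the largest exponent of $Y_b$ in the expansion of $f$. Then $j(d-\sqrt2)\le m$, so $2j\le m$. Also
$$x^jf\in K[x,Z_b]\cap R=A[x,z]\subset A[1/a][z,W_b].$$
The leading terms of $z$ and $W_b$ are $-\lambda_bx$ and $bZ_b$. So the monomials $z^iW_b^l$ have distinct degrees $i\sqrt2+l$. The leading term $Ix^jZ_b^m$ of $x^jf$ must therefore come from $z^jW_b^m$, and
$$I\in\lambda_b^jb^mA[1/a]=b^{m-j}A[1/a].$$
Thus $I^2/b^m\in A[1/a]\cap A[1/b]=A$. ∎

**Proposition 6.2.** *Let $v$ be a wall, and let $f\in R$ be such that $v(f)$ is a positive integer. Then every admissible $u$ satisfies $u(f)\ge v(f)$. Equality implies $R_v\subset R_u$.*

*Proof.* Translating by $G$, we may assume $v=v_b$. Let $IZ_b^m$ be the leading term of $f$. By Lemma 6.1, $I^2\in\tau^{3m}A$, so $2u(I)\ge3m\,u(\tau)$. Proposition 5.1(1) gives
$$u(f)\ge m+\tfrac m2\,u(\tau)\ge m.$$
Equality forces $u(t_i)=0$ for all $i$, and hence $A\subset R_u$. ∎

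**Lemma 6.3.** *Let $v=gv_b$ be a wall with $A\subset R_v$. Let $(X,Y,Z)$ be a chart with $v(Z)\le1$.*

1. *The automorphism $g$ fixes $A$ pointwise, $g(Z_b)=Z$, and $g(x)\in K^*X\cup K^*Y$.*
2. *If the chart is $(x,Y_{b'},Z_{b'})$ with $b'\in\mathcal B$, then $b=b'$ and $g=1$.*

*In particular, $(g,b)\mapsto gv_b$ is a bijection from $G\times\mathcal B$ onto the set of walls.*

*Proof.* (1) By (6.1), $g$ preserves $A$, $K$ and $S$. Put $(X',Y',Z')=(gx,gY_b,gZ_b)$. The decomposition (4.1) also holds for this triple. Moreover $X'Y'=P^g(Z')$, where $P^g$ is obtained by applying $g$ to the coefficients of $P$.

Since $v_b(g^{-1}Z)\le1$, we have $g^{-1}Z\in K+KZ_b$. So $Z'=cZ+c'$ with $c\in K^*$ and $c'\in K$. Inverting the nonzero elements of $K[Z]=K[Z']$ in $S$ gives
$$K(Z)[X^{\pm1}]=K(Z)[X'^{\pm1}].$$
Comparing units shows that $X'\in K(Z)^*X^{\pm1}$. Hence the unordered pairs $\{K(Z)X',K(Z)Y'\}$ and $\{K(Z)X,K(Z)Y\}$ coincide. Intersecting with $S$ gives
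$$\{K[Z]X',K[Z]Y'\}=\{K[Z]X,K[Z]Y\}.$$
So $X',Y'$ are $K^*$-multiples of $X,Y$ in some order, and
$$P^g(cZ+c')=c^dP(Z).$$
The coefficient of $Z^{d-1}$ gives $c'=0$, because $d\ne0$ in $k$. The coefficients of $Z^{d-2}$ and $Z^{d-3}$ give $c^2=c^3=1$, so $c=1$. The remaining coefficients give $g(t_i)=t_i$.

(2) We have $\{c\in A:cZ_b\in R\}=bA$. Since $g$ is an $A$-automorphism of $R$ with $g(Z_b)=Z_{b'}$, it follows that $bA=b'A$, so $b=b'$. Thus $g$ fixes $W_b$. As $W_b\equiv\pm x\pmod{t_1R}$, we obtain
$$g(x)\equiv x\pmod{t_1R}.\tag{6.2}$$

Suppose that $g(x)=cY_b=cx^{-1}P(z+\lambda_bx)$ with $c\in K^*$, and expand it in $A[x^{\pm1},z]$. The coefficient of $x^{d-1}z^0$ is $c\lambda_b^d$, so $c\lambda_b^d\in A$. The coefficient of $x^1z^0$ lies in $c\lambda_b^2A$. Since $\lambda_b$ has a pole along $t_1=0$ and $d>2$, this coefficient is divisible by $t_1$. This contradicts (6.2).

Hence $g(x)=cx$ with $c\in K^*$. Both $c$ and $c^{-1}$ lie in $A$, so $c\in k^*$, and (6.2) gives $c=1$. Now $g$ fixes $K$, $x$ and $Z_b$, so $g=1$.

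The last assertion follows by applying (2) when $gv_b=v_{b'}$. ∎

**Proposition 6.4.** *Let $v,v'$ be walls. If $v(f)$ and $v'(f)$ are both positive integers for some $f\in R$, then $v=v'$.*

*Proof.* We may assume $v'=v_{b'}$ and $v=gv_b$. Proposition 6.2, applied in both directions, gives $v(f)=v'(f)$ and $A\subset R_v$. By (6.1), the elements $g(t_i)$ generate $K$. They have weight $0$ in the presentation of $v$ as a monomial degree in $(gt_1,\dots,gt_s,gx,gZ_b)$. So Proposition 5.1(2) applies with $u=v$ and gives $v(Z_{b'})\le1$. Lemma 6.3(2) concludes the proof. ∎

## 7. The tree

### The two sides of a wall

Let $v$ be a wall. For $f\in L^*$, write $v(f)=i+j\sqrt2$ with $i,j\in\mathbb Z$, and put $\sigma_v(f)=j$. This defines a homomorphism $\sigma_v:L^*\to\mathbb Z$.

**Lemma 7.1.** *If $u$ is admissible, then $\sigma_v$ is nonzero and of constant sign on $R_u\setminus R_v$.*

*Proof.* This set is closed under multiplication. If the assertion failed, the set would therefore contain some $f$ with $\sigma_v(f)=0$. Then $v(f)$ would be a positive integer while $u(f)=0$, contrary to Proposition 6.2. ∎

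Let $g\in G$. At least two of the coordinates $g(x_1),\dots,g(x_n)$ lie outside $R_v$, since $R_v$ has transcendence degree $n-2$. Any two coordinates lie in a common $R_u$: give a third coordinate weight $1$ and all the others weight $0$.

By Lemma 7.1, $\sigma_v$ has the same nonzero sign on all the $g(x_i)\notin R_v$. Call this sign $\varepsilon_v(g)\in\{\pm1\}$. With $f_g=g(x_1\cdots x_n)$, we have
$$v(f_g)>0,\qquad\varepsilon_v(g)=\operatorname{sign}\sigma_v(f_g),\qquad\varepsilon_{hv}(hg)=\varepsilon_v(g)\quad(h\in G).$$

Let $\Delta(g,g')$ be the set of walls $v$ with $\varepsilon_v(g)\ne\varepsilon_v(g')$, and define
$$H=\{h\in G:\Delta(1,h)=\emptyset\}.$$
The condition $\Delta(g,g')=\emptyset$ is a left-invariant equivalence relation on $G$. So $H$ is a subgroup, and the equivalence classes are the cosets $gH$.

An automorphism fixing $n-1$ variables fixes, for each wall $v$, a variable outside $R_v$. It therefore lies in $H$. Thus $T_n\subset H$.

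**Lemma 7.2.**

1. *For distinct walls $v,v'$, the map $(\varepsilon_v,\varepsilon_{v'}):G\to\{\pm1\}^2$ is not surjective.*
2. *Every set $\Delta(g,g')$ is finite.*

*Proof.* (1) Otherwise there are four vectors $(\sigma_v(f_g),\sigma_{v'}(f_g))\in\mathbb Z^2$, one in each open quadrant. Their convex hull contains $0$. So some nonempty product $f$ of powers of the four $f_g$ satisfies $\sigma_v(f)=\sigma_{v'}(f)=0$. This contradicts Proposition 6.4.

(2) For $v\in\Delta(g,g')$, put
$$f=f_g^{\,|\sigma_v(f_{g'})|}\,f_{g'}^{\,|\sigma_v(f_g)|}.$$
Then $v(f)$ is a positive integer. The pair $(v(f_g),v(f_{g'}))$ determines $f$, and so it determines $v$ by Proposition 6.4. It remains to show that only finitely many pairs occur.

Let $\deg$ be the ordinary degree. Proposition 6.2 with $u=\frac1n\deg$ gives
$$\min\big(v(f_g),v(f_{g'})\big)\le\tfrac1n\max(\deg f_g,\deg f_{g'}).$$
Since $0\le v(gx_i)\le v(f_g)$, we also have $v(f_{g'})\le c\,v(f_g)$, where $c$ is the degree of $f_{g'}$ in the coordinates $gx_i$. The symmetric bound holds as well. So both values are bounded independently of $v$. They lie in $\mathbb N+\mathbb N\sqrt2+\mathbb N(d-\sqrt2)$, whose bounded subsets are finite. ∎

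**Lemma 7.3.** *For every $b\in\mathcal B$, we have $\Delta(1,g_b)=\{v_b\}$.*

*Proof.* Let $v$ be a wall.

*Case 1: $A\not\subset R_v$.* Choose $c\in A\setminus R_v$, and let $g\in\{1,g_b\}$. One of the $n-1$ coordinates $t_2,\dots,t_s,g(x),g(y)$ lies outside $R_v$. That coordinate and $c$ both lie in $R_u$, for $u=gu_{1,0}$ or for $u=gu_{1,d}$. By Lemma 7.1, $\varepsilon_v(g)=\operatorname{sign}\sigma_v(c)$ for both choices of $g$. So $v\notin\Delta(1,g_b)$.

*Case 2: $A\subset R_v$.* Then $R_v=A$, and $v$ vanishes on $K^*$. For $i=1,2,3$, let $(X_i,Y_i,Z_i)$ be the chart of $\gamma_i$, where
$$\gamma_1=e_x(\lambda_b),\qquad\gamma_2=\gamma_1e_y(\mu_b),\qquad\gamma_3=\gamma_2e_x(-\lambda_b)=g_be_y(\mu_b).$$
These charts form a chain:
$$x=X_1,\qquad Y_1=Y_2,\qquad X_2=X_3,\qquad Y_3=g_b(y).\tag{7.1}$$
After clearing denominators from $A$, Lemma 7.1 with $u_{\gamma_i,0}$ and $u_{\gamma_i,d}$ shows that $\sigma_v$ is nonzero on these four elements. Its signs at the two ends of the chain are $\varepsilon_v(1)$ and $\varepsilon_v(g_b)$.

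We claim that *if $\sigma_v(X_i)$ and $\sigma_v(Y_i)$ have opposite signs, then $i=1$ and $v=v_b$.*

To see this, choose $j,l\ge1$ and $c\in A\setminus\{0\}$ such that $f=cX_i^jY_i^l$ lies in $R$ and $\sigma_v(f)=0$. Proposition 6.2 with $u_{\gamma_i,0}$ and $u_{\gamma_i,d}$ gives $v(f)\le d\min(j,l)$. On the other hand, $v(Z_i)>0$, so
$$v(f)\ge\min(j,l)\,v(X_iY_i)=\min(j,l)\,v(P(Z_i))=d\min(j,l)\,v(Z_i).$$
Hence $v(Z_i)\le1$. Write $v=gv_{b'}$. Lemma 6.3(1) gives $b'Z_i=g(W_{b'})\in R$.

Now $Z_2=\gamma_1(z+\mu_by)$ and $Z_3=g_b(z+\mu_by)$, and both $\gamma_1$ and $g_b$ are $A$-automorphisms of $R[1/b]$. If $i$ were $2$ or $3$, we would get $b'\mu_b\in A[1/b]$. This is impossible, since $a$ is a nonunit coprime to $bb'$. So $i=1$, and Lemma 6.3(2) gives $v=v_b$. The claim follows.

Thus for $v\ne v_b$ there is no sign change along (7.1). For $v=v_b$ there is exactly one, because $\sigma_{v_b}(X_1)=1$ and $\sigma_{v_b}(Y_1)=-1$. ∎

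### Proof of Theorem B

Let $\mathcal T$ be the graph with vertex set $G/H$ and, for each $(g,b)\in G\times\mathcal B$, an oriented edge from $gH$ to $gg_bH$. By Lemma 6.3, the map $(g,b)\mapsto gv_b$ identifies edges with walls. Each $\varepsilon_v$ is a function on the vertices. By Lemma 7.3, it changes sign across the edge corresponding to $v$ and across no other edge. Therefore $\mathcal T$ has no circuits, and in particular no loops or multiple edges.

We show that $gH$ and $g'H$ are joined by a path, by induction on the finite number $|\Delta(g,g')|$. If it is $0$, the vertices coincide. Otherwise take $v\in\Delta(g,g')$. Let $hH$ and $h'H$ be the ends of its edge, labelled so that $\varepsilon_v(h)=\varepsilon_v(g)$.

Let $v'\in\Delta(g,h)$. Then $v'\ne v$, so $\varepsilon_{v'}(h)=\varepsilon_{v'}(h')$. If $v'\notin\Delta(g,g')$, then $(\varepsilon_v,\varepsilon_{v'})$ takes four different values on $g,g',h,h'$, contrary to Lemma 7.2(1). Hence
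$$\Delta(g,h)\subset\Delta(g,g')\setminus\{v\}.$$
The same inclusion holds for $\Delta(h',g')$, by symmetry. By induction, $gH$ is joined to $hH$, and $h'H$ to $g'H$. So $\mathcal T$ is a tree.

The group $G$ acts on $\mathcal T$ preserving orientations. It is transitive on vertices, with stabilizer $H$. It acts freely on edges, with one orbit for each $b\in\mathcal B$. The quotient graph of groups thus has one vertex, with group $H$, and one loop with trivial edge group for each $b$. The Bass–Serre structure theorem [Se, I.5.4] identifies $G$ with its fundamental group:
$$G=H*F,\qquad F\text{ free with basis }(g_b)_{b\in\mathcal B}.$$
This proves Theorem B. ∎

## 8. Proof of Corollary C

(1) The map $\psi\mapsto\mathrm{id}_H*\psi$ embeds $\operatorname{Aut}(F)$ in $\operatorname{Aut}(G_n)$, and its image fixes $T_n$ pointwise. A standard automorphism is conjugation by a bijection of $\mathbb C^n$. If it fixes $T_n$ pointwise, that bijection commutes with all translations, so it is a translation. It also commutes with $-\mathrm{id}$, so it is the identity.

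(2) Let $\pi:G_n\to F$ be the retraction killing $H$. The identity component of a complex affine algebraic group is generated by copies of $\mathbb C^+$ and $\mathbb C^*$, which are divisible. A free group has no nontrivial divisible or finite subgroups. Hence every algebraic subgroup of $G_n$ lies in the proper subgroup $\ker\pi$.

(3) Over any field, $\pi$ kills $T_n$, and its restriction to the subgroup of Jacobian determinant $1$ is surjective. Every group of cardinality at most the rank of $F$ is a quotient of $F$. Finally, killing one basis element of $F$ gives a proper quotient of $H*F$ that is isomorphic to $H*F$. ∎
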